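# A minimal Turing degree with no strong minimal cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yates asked whether every minimal Turing degree has a strong minimal cover. We show that the answer is no. We construct a perfect tree $S$ of minimal, hyperimmune-free degree such that a path of $S$ computes $S$ if and only if $S$ computes that path. The degree of $S$ therefore has the cupping property. The proof is a forcing argument whose conditions are towers of balanced tables, a device from Zimand's work on extracting Kolmogorov complexity.

## 1. Introduction

A degree $\mathbf b$ is a *strong minimal cover* of $\mathbf a$ if the degrees strictly below $\mathbf b$ are exactly the degrees $\le\mathbf a$. A degree $\mathbf a$ has the *cupping property* if for every $\mathbf b>\mathbf a$ there is $\mathbf c<\mathbf b$ with $\mathbf a\vee\mathbf c=\mathbf b$. Such a degree has no strong minimal cover.

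A long-standing question of Yates asks whether every minimal degree has a strong minimal cover; see [9, Question 1.1].

**Previous results.** The following degrees are known to have strong minimal covers:

- the c.e. traceable degrees (Ishmukhametov [5]);
- the hyperimmune-free degrees that are not fixed-point-free (Lewis [9]);
- the 2-random degrees (Barmpalias and Lewis [1]).

Kumabe and Lewis [8] constructed a fixed-point-free minimal degree, which these results do not cover. Cai, Greenberg and McInerney [2] showed that such a degree can still have a strong minimal cover.

In the other direction, the PA degrees (Kučera [7]) and the array noncomputable degrees (Downey, Jockusch and Stob [3]) have the cupping property. None of these degrees is minimal. Kučera's theorem gives a hyperimmune-free degree with the cupping property, which Lewis [9] describes as perhaps the strongest result on the negative side of Yates' question. To my knowledge the question has remained open.

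**New results.**

**Theorem.** *There is a tree $S\subseteq\omega^{<\omega}$, in which every node has exactly two children, such that:*

1. *$S$ has minimal and hyperimmune-free Turing degree;*
2. *for every path $C$ of $S$, we have $S\le_T C$ if and only if $C\le_T S$.*

*There are continuum many such trees.*

**Corollary.** *Continuum many hyperimmune-free minimal degrees have the cupping property. In particular, they have no strong minimal cover.*

*Proof.* Let $X\in2^\omega$ with $X>_TS$. Let $C$ be the path of $S$ that turns left or right according to the bits of $X$. Then $C\le_TX$ and $S\oplus C\equiv_TX$. Hence $C\not\le_TS$, so $S\not\le_TC$, and therefore $C<_TX$. ∎

**Method and credit.** Zimand [10] extracts Kolmogorov complexity using *balanced tables*. These are colourings in which every large rectangle sees the colours in roughly the right proportions. They exist by a union bound, are found by exhaustive search, and are applied block by block.

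We use a sparse, many-dimensional version, in which every colour occurs in every large box. Each level of $S$ is a cell of a table, and the colour of that cell is the previous level. Any two nodes on a level determine the whole past, yet confining the nodes to large sets excludes no past. Our forcing preserves this property, except along finitely many paths.

Short cycles are removed from the tables as in Erdős and Hajnal [4]. Computable trees with small c.e. bad sets come from bushy tree forcing [8, 6, 2]. The route to cupping through a perfect tree and a colouring argument comes from Lewis's proof of Kučera's theorem [9]. The main new step is Lemma 6, which forces convergence without destroying the box property.

## 2. Tables and trees

A *cycle of length $\ell$* among $K$-tuples consists of distinct tuples $u^1,\dots,u^\ell$ and coordinates $s_h\ne s'_h$ such that $u^h(s'_h)=u^{h+1}(s_{h+1})$ for all $h$ modulo $\ell$. A cycle of length 1 is thus a tuple with a repeated entry.

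**Lemma 1.** *For all $K\ge2$, $m\ge1$ and $0<\varepsilon\le1$, there are $L$ and disjoint sets $H_1,\dots,H_m\subseteq[L]^K$ such that:*

- *each $H_a$ meets every box $R_1\times\dots\times R_K$ with all $|R_s|\ge\varepsilon L$;*
- *$\bigcup_aH_a$ has no cycle of length at most 3.*

*Proof.* Let $c=\lceil8K\varepsilon^{-K}\rceil$. For each colour $a$, sample $cL$ tuples independently and uniformly.

A fixed box as above contains at least $8KL$ samples of colour $a$ in expectation. By the Chernoff bound, it contains fewer than $4KL$ with probability at most $e^{-KL}$. There are at most $m2^{KL}$ pairs of a colour and a box. So, with probability tending to 1 as $L\to\infty$, every such box contains at least $4KL$ samples of every colour.

The expected number of cycles of length $\ell\le 3$ among the samples is at most $(mcLK^2)^\ell L^{-\ell}$, which does not depend on $L$. Here two samples with equal values count as a cycle of length 2. With probability tending to 1 there are therefore fewer than $L$ short cycles. Delete one sample from each. ∎

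Fix an increasing computable function $\alpha$, with $\alpha(x)\ge x$, that eventually dominates every primitive recursive function.

We define finite sets $V_n\subseteq\omega^n$ of *vertices* and finite sets $E_n$ of *edges*. An edge in $E_n$ is an injection $\{0,1\}^n\to V_n$, and its values are called its vertices. Put
$$N_n=3+|V_n|+|E_n|.$$

Let $V_0$ contain only the empty string, and let $E_0$ contain the unique possible map. Given level $n$, apply Lemma 1 with coordinates $\{0,1\}^{n+1}$, colours $\sigma\in E_n$, and $\varepsilon=1/\alpha(N_n)$. Find $L$ and the sets $H_\sigma$ by exhaustive search. Let $V_{n+1}=V_n\times[L]$, and let $E_{n+1}$ consist of the maps
$$\tau(s)=\sigma(s{\restriction}n)^\frown u(s)\qquad(\sigma\in E_n,\ u\in H_\sigma).$$
We say that this $\tau$ *extends* $\sigma$, and we close this relation reflexively and transitively.

The absence of short cycles gives two facts.

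**(G1)** Two distinct vertices of $V_n$ lie in at most one edge of $E_n$.

**(G2)** A nonempty family of pairwise intersecting edges of $E_n$ has a common vertex.

To see these, note that distinct vertices of an edge have distinct last entries. So a failure of (G1) gives a cycle of length 2. For (G2), suppose two edges of the family meet at $x$ and a third omits $x$. By (G1), the third meets them at two different vertices. This gives a cycle of length 3.

Let $\Omega$ be the compact space of sequences $A=(A_n)$, where $A_n\in E_n$ and $A_{n+1}$ extends $A_n$. The vertices of the edges $A_n$ form a tree $S^A$ in which every node has two children. By (G1), $S^A\equiv_TA$. The paths of $S^A$ are
$$C^A_Z=\bigcup_nA_n(Z{\restriction}n)\qquad(Z\in2^\omega).$$
We call $Z$ the *address* of the path. Note that $A\oplus C^A_Z\equiv_TA\oplus Z$.

## 3. The forcing

### Scales

A *scale* on a finite set is a family of subsets, called *small*, that contains $\varnothing$ and is closed under subsets. A set is *$r$-large* if it is not a union of $r$ small sets. *Large* means 1-large.

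A set is $r$-large exactly when each of its $r$-colourings has a large colour class. If $X\cup X'$ is $(a+b)$-large, then $X$ is $a$-large or $X'$ is $b$-large.

Suppose each node of a levelled forest carries a scale on its children. These scales *compose*. For a set $X$ on the level of $v$, say that $X$ is large at $v$ if $v\in X$. For $X$ on a later level, say that $X$ is large at $v$ if the children of $v$ at which $X$ is large form a large set. This defines a scale on the descendants of $v$ at each level. Only the part of $X$ above $v$ matters.

Let $x$ range over any level between those of $v$ and $X$. Then:

**(S1)** $X$ is large at $v$ if and only if $\{x:X\text{ is large at }x\}$ is large at $v$.

**(S2)** If $\{x:X\text{ is }r\text{-large at }x\}$ is $r$-large at $v$, then $X$ is $r$-large at $v$.

The first follows by induction. For the second, take an $r$-colouring of $X$. Colour each such $x$ by a colour whose class is large at $x$, and apply (S1).

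### Conditions

A condition $P$ has the following components. All of them except $B$ are computable.

1. **A tree of edges.** There are levels $n_0<n_1<\cdots$ and sets $T_i\subseteq E_{n_i}$. The set $T_0$ has one member, the *stem*. Each member of $T_{i+1}$ extends a member of $T_i$. Write $T=\bigcup_iT_i$ and $U_i=V_{n_i}$.

2. **Finitely many selectors.** An *address map* is a computable map $\zeta:T\to2^{<\omega}$ that preserves extension and sends $T_i$ into $\{0,1\}^{n_i}$. The selectors are address maps. The vertices $\tau(\zeta(\tau))$, for selectors $\zeta$, are *special* in $\tau$. The other vertices of $\tau$ are *free*.

3. **Scales.** Each $v\in U_i$ has a scale on its extensions in $U_{i+1}$. Each $\tau\in T_i$ has a scale on its children, that is, its extensions in $T_{i+1}$.

4. **Ranks.** There are integers $3\le r_0\le r_1\le\cdots$. For every primitive recursive $g$, we have $r_i\ge g(N_{n_i})$ for almost all $i$.

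5. **A bad set.** The set $B\subseteq T$ is c.e., is closed under extension in $T$, and omits the stem. The set $B\cap T_{i+1}$ is small at every $\tau\in T_i\setminus B$.

If $\rho$ extends $\tau$, then every vertex of $\rho$ above a free vertex of $\tau$ is free in $\rho$.

For $\tau\in T_i$, $j\ge i$ and $R\subseteq U_j$, define
$$\operatorname{Box}_\tau(R)=\{\rho\in T_j\text{ extending }\tau:\text{ every vertex of }\rho\text{ above a free vertex of }\tau\text{ is in }R\}.$$
Say that $R$ is *large for* $\tau$ if it is large at every free vertex of $\tau$. A condition must satisfy the following for $j=i+1$.

**(L1)** $U_j$ is $r_i$-large at every $v\in U_i$.

**(L2)** If $\tau\in T_i$ and $R\subseteq U_j$ is large for $\tau$, then $\operatorname{Box}_\tau(R)$ is $r_i$-large at $\tau$.

To *pad* $R$ is to add to it all vertices of $U_j$ that are not above a free vertex of $\tau$. Padding does not change the box.

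**Lemma 2.** *(L1) and (L2) hold for all $j\ge i$. Also, $B\cap T_j$ is small at every $\tau\in T_i\setminus B$. So for such $\tau$, every box as in (L2) has a member outside $B$.*

*Proof.* Use induction on $j-i$. The case $j=i$ is trivial. The statements about (L1) and $B$ follow from (S2) and (S1).

For (L2), pad $R$ and let $R'=\{x\in U_{i+1}:R\text{ is large at }x\}$. Then $R'$ is large for $\tau$, so $\operatorname{Box}_\tau(R')$ is $r_i$-large at $\tau$. For each $\rho$ in this box, $R$ is large for $\rho$. Hence $\operatorname{Box}_\rho(R)\subseteq\operatorname{Box}_\tau(R)$ is $r_i$-large at $\rho$. Apply (S2). ∎

Let $[P]$ be the set of $A\in\Omega$ with $A_{n_i}\in T_i\setminus B$ for all $i$. It is closed, and it is nonempty by Lemma 2. For an address map $\zeta$ and $A\in[P]$, write $\zeta(A)=\bigcup_i\zeta(A_{n_i})$. Then $\zeta(A)\le_TA$.

A condition $P'$ *extends* $P$ if $T'\subseteq T$, $[P']\subseteq[P]$, and the selectors of $P$ restrict to selectors of $P'$. Only Lemma 11 will add a selector.

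The initial condition has $n_i=i$, $T_i=E_i$, $r_i=\alpha(N_i)$, no selectors, and $B=\varnothing$. A set of children of a vertex is small if its density is less than $1/r_i$. A set of children of an edge is small only if it is empty. Then (L1) is clear, and (L2) is the box property of Lemma 1.

We can *move the stem* to any $\tau\in T\setminus B$ by keeping only the extensions of $\tau$. Such $\tau$ exist in every $T_i$. So whenever we extend a condition, we may first assume that $r_0\ge81$. We then put
$$t_i=\lfloor r_i^{1/4}\rfloor\ge3.$$
The sequence $(t_i)$ also satisfies the growth requirement in item 4.

## 4. Abundant sets

Fix a condition $P$. Call $X\subseteq T_{i+1}$ *robust at* $\tau\in T_i$ if
$$X\cap\operatorname{Box}_\tau(U_{i+1}\setminus D)\ \text{ is $t_i$-large at }\tau$$
for every $D\subseteq U_{i+1}$ that is $t_i$-large at no free vertex of $\tau$.

The non-robust sets form a second scale on the children of $\tau$. Composing these scales defines when a set $X\subseteq T_j$ is robust at $\tau$, for any $j\ge i$.

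**Lemma 3.**

(a) *For $\tau\in T_i$ and $j\ge i$, the set $T_j$ is not a union of two sets that are non-robust at $\tau$.*

(b) *Let $W^*\supseteq B$ be a c.e. subset of $T$, and let $\tau\in T\setminus W^*$. Suppose that $W^*\cap T_{l+1}$ is non-robust at every $\rho\in T_l\setminus W^*$ that extends $\tau$. Then $P$ has an extension $P'$ with stem $\tau$ such that no $A\in[P']$ passes through a member of $W^*$ extending $\tau$.*

*Proof.* Let $\rho\in T_i$ and $t=t_i$. Let $R\subseteq U_{i+1}$ be $(t^2+1)$-large at every free vertex of $\rho$. We claim that $\operatorname{Box}_\rho(R)$ is not a union of $t$ non-robust sets.

Suppose it is, and let $D_1,\dots,D_t$ witness their non-robustness. Then $R'=R\setminus\bigcup_kD_k$ is large for $\rho$. But $\operatorname{Box}_\rho(R')$ is covered by $t$ sets that are not $t$-large, hence by $t^2\le r_i$ small sets. This contradicts (L2).

Taking $R=U_{i+1}$ and applying (S2) to the robustness scales proves (a).

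For (b), restrict $T$ to the extensions of $\tau$. Declare a vertex set small at $v\in U_i$ if it was not $(t_i^2+1)$-large there. Use the robustness scales on edges, and use the ranks $t_i$. Then (L1) holds because $t_i(t_i^2+1)\le r_i$, and (L2) is the claim above.

Let the new bad set be the closure under extension of $\{\rho\in W^*:\rho\text{ extends }\tau\}$. The hypothesis on $W^*$ gives item 5. ∎

Let $W$ be closed under extension in $T$, with $B\subseteq W\subseteq T$. Put
$$W^*=\{\tau\in T: W\cap T_j\text{ is robust at }\tau\text{ for some }j\}.$$
Call $W$ *abundant* if $W^*=T$.

By Lemma 3(a), if some $j$ works for $\tau$, then so does every larger $j$. Since levels are finite, it follows that $\rho\in W^*$ whenever $W^*\cap T_{l+1}$ is robust at $\rho\in T_l$. Also $W\subseteq W^*$, and $W^*$ is c.e. if $W$ is. So Lemma 3(b) gives:

**(Av)** If $W$ is c.e. and not abundant, then $P$ has an extension $P'$ such that no $A\in[P']$ passes through $W$.

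**Lemma 4.** *Let $W$ be abundant. For each $i$ there is $j>i$ with the following property. If $\tau\in T_i$, and $D\subseteq U_j$ is $t_i$-large at no free vertex of $\tau$, then $W\cap\operatorname{Box}_\tau(U_j\setminus D)$ is $t_i$-large at $\tau$.*

*Proof.* Choose $j>i$ such that $W\cap T_j$ is robust at every member of $T_i$. Put $t=t_i$. By downward induction on $l\in[i,j]$, we prove the assertion, with this $t$, for every $\tau\in T_l$ at which $W\cap T_j$ is robust. The case $l=j$ is trivial.

Let $l<j$. Discard the part of $D$ that is not above a free vertex of $\tau$, and put
$$D'=\{x\in U_{l+1}:D\text{ is }t\text{-large at }x\}.$$
By (S2), $D'$ is $t$-large at no free vertex of $\tau$. Since $t\le t_l$, robustness gives a $t$-large set of children $\rho\in\operatorname{Box}_\tau(U_{l+1}\setminus D')$ at which $W\cap T_j$ is robust.

No such $\rho$ has a vertex in $D'$. By induction, $W\cap\operatorname{Box}_\rho(U_j\setminus D)$ is $t$-large at $\rho$. This set is contained in $\operatorname{Box}_\tau(U_j\setminus D)$, so (S2) completes the step. ∎

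## 5. Blocks

We keep $P$ fixed. A block is a candidate for one step of an extension of $P$.

Let $\varnothing\ne F\subseteq T_i$ and $j>i$. A *block on $F$ of height $j$* consists of:

- a set $G\subseteq T_j$ of extensions of members of $F$;
- for each $v\in U_i$, a scale on the extensions of $v$ in $U_j$.

The block *has rank $r$* if, with these vertex scales:

- $U_j$ is $r$-large at every $v\in U_i$;
- $G\cap\operatorname{Box}_\tau(R)$ is $r$-large at $\tau$ whenever $\tau\in F$ and $R\subseteq U_j$ is large for $\tau$.

Largeness of edge sets always refers to the composed scales of $P$. A block of rank $r$ also has every smaller rank. We use only ranks at most $t_i$.

There are two basic operations.

**Prolongation.** To prolong a block to height $h\ge j$, take all extensions in $T_h$ of members of $G$. Compose the block's vertex scales with those of $P$ from $j$ to $h$. This preserves rank, by the proof of Lemma 2.

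**Thinning.** For $\tau\in F$, a *$\tau$-thinning* removes some extensions of $\tau$ from $G$ and enlarges the families of small sets at the free vertices of $\tau$. It changes nothing else. The box requirement for each other member of $F$ is automatically preserved, because fewer vertex sets are large.

If $\tau$ and $\tau'$ have no common vertex, then a $\tau$-thinning and a $\tau'$-thinning of the same block can be performed together. If each has rank $r$, so does the result.

**Lemma 5.** *Take a block of rank $r^2$, where $r\ge2$, and a 2-colouring of the extensions in $G$ of some $\tau\in F$. There is a $\tau$-thinning of rank $r$ in which these extensions all have the same colour.*

*Proof.* Let $G_0,G_1$ be the colour classes.

Suppose first that $G_0\cap\operatorname{Box}_\tau(R)$ is $r$-large whenever $R$ is $r$-large at every free vertex of $\tau$. Keep $G_0$, and at those vertices declare a set small if it was not $r$-large. This gives rank $r$.

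Otherwise fix a counterexample $R$. Keep $G_1$, and at the free vertices of $\tau$ declare $X$ small if $X\cap R$ was small. The whole level is still $r$-large at these vertices. If $X$ is now large for $\tau$, then $G\cap\operatorname{Box}_\tau(X\cap R)$ is $r^2$-large. Its part in $G_0$ is not $r$-large, so its part in $G_1$ is. ∎

By iteration, rank $r^4$ suffices for three colours, and rank $r^{2k}$ suffices for $k$ colours.

The next lemma is the heart of the proof. Entering an abundant set may force the paths into very particular places. We therefore provide many windows in which the entry can take place. For any colouring of vertices, we show that some colour stays attainable through all but a few of these windows.

Put $f(r)=3r\,2^{r^2+1}$.

**Lemma 6.** *Let $W$ be abundant and $r\ge N_{n_i}$. Take a block on $F\subseteq T_i$ of rank $f(r)\le t_i$, and let $\tau\in F$. Some prolongation of the block has a $\tau$-thinning of rank $r$ in which all extensions of $\tau$ lie in $W$.*

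*Proof.* Put $M=r^2+1$ and $a=r2^M$, so that $f(r)=3a$. Let $j_0$ be the height of the block. Choose $j_0<j_1<\dots<j_M$ such that $j_{m+1}$ is given by Lemma 4 for $j_m$. Prolong the block to height $h=j_M$.

For $X\subseteq U_h$ and $m<M$, put
$$D_m(X)=\{y\in U_{j_{m+1}}:X\text{ is small at }y\},$$
$$Q_m(X)=\{x\in U_{j_m}:D_m(X)\text{ is not }2a\text{-large at }x\}.$$

Let $v$ be a free vertex of $\tau$. Say that window $m$ is *open for $X$ at $v$* if $Q_m(X)$ is large at $v$ in the prolongation to $j_m$. Call $X$ *wide at $v$* if all but at most $r$ of the $M$ windows are open.

Our thinning keeps exactly those extensions of $\tau$ that lie in $W$. At each free vertex of $\tau$, its small sets are the sets that are not wide. There are three things to check.

*Step 1: this is a thinning.* The set $Q_m(X)$ increases with $X$, so supersets of wide sets are wide.

Suppose $x\in Q_m(X)$. Since $U_{j_{m+1}}$ is $3a$-large at $x$, the complement of $D_m(X)$ is large at $x$. So $X$ is large at $x$. A wide set has an open window, and is therefore large at $v$ by (S1). In particular, $\varnothing$ is not wide.

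*Step 2: every $r$-colouring of $U_h$ has a class that is wide at $v$.* Let $X_1,\dots,X_r$ be the classes. For $x\in U_{j_m}$, let
$$\operatorname{Col}(x)=\{c:X_c\text{ is large at }x\}.$$
By downward induction on $m$, we give each $x\in U_{j_m}$ a label $(c,I)$, with $I\subseteq\{m,\dots,M-1\}$, such that:

- $c\in\operatorname{Col}(x)$ and $|I|<|\operatorname{Col}(x)|$;
- $Q_l(X_c)$ is large at $x$ for every $l\in\{m,\dots,M-1\}\setminus I$.

There are at most $a$ possible labels. For $m=M$, use the colour of $x$ and $I=\varnothing$.

Let $m<M$, and consider the extensions $y\in U_{j_{m+1}}$ of $x$. By (S1), those with $\operatorname{Col}(y)\not\subseteq\operatorname{Col}(x)$ form a union of $r$ sets that are small at $x$. There are two cases.

- Suppose the $y$ with $\operatorname{Col}(y)\subsetneq\operatorname{Col}(x)$ form an $a$-large set. Then a large set of them share a label $(c,I)$. Give $x$ the label $(c,I\cup\{m\})$.

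- Otherwise the $y$ with $\operatorname{Col}(y)\ne\operatorname{Col}(x)$ do not form a $2a$-large set. So the $y$ with $\operatorname{Col}(y)=\operatorname{Col}(x)$ form an $a$-large set, and a large set of them share a label $(c,I)$. Give $x$ this label. Since $c\in\operatorname{Col}(x)$, every $y\in D_m(X_c)$ has $\operatorname{Col}(y)\neq\operatorname{Col}(x)$. Hence $x\in Q_m(X_c)$, as required for $l=m$.

In both cases the requirements for $l>m$ follow from (S1).

Finally, $U_{j_0}$ is $a$-large at $v$. So some label $(c,I)$ is shared by a subset of $U_{j_0}$ that is large at $v$. Every window outside $I$ is then open for $X_c$ at $v$, and $|I|<r$.

*Step 3: the box requirement for $\tau$.* Let $R\subseteq U_h$ be wide at every free vertex of $\tau$, and pad it. There are at most $r$ free vertices, and $M>r^2$. So some window $m$ is open for $R$ at all of them.

In the prolongation to $j_m$, the edges $\rho\in\operatorname{Box}_\tau(Q_m(R))$ therefore form a set that is $r$-large at $\tau$.

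Fix such a $\rho$. Because of the padding, $D_m(R)$ contains only vertices above free vertices of $\tau$. So $D_m(R)$ is $2a$-large at no vertex of $\rho$. Since $2a\le t_{j_m}$, Lemma 4 shows that
$$W\cap\operatorname{Box}_\rho\bigl(U_{j_{m+1}}\setminus D_m(R)\bigr)$$
is $r$-large at $\rho$.

A member $\rho'$ of this set has no vertex in $D_m(R)$. Thus $R$ is large for $\rho'$, and $\operatorname{Box}_{\rho'}(R)$ is $r$-large at $\rho'$ by Lemma 2. All members of this last box belong to the prolonged block, to $W$, and to $\operatorname{Box}_\tau(R)$. Two applications of (S2) finish the proof. ∎

A block *refines* another block on the same $F$ if each of its edges extends an edge of the other. A *task* is a c.e. property of blocks on $F$ that is preserved under refinement. Put $\varphi(r)=f(r^{2r})$.

**Lemma 7 (fusion).** *Suppose that each nonempty $F\subseteq T_i$ is assigned, uniformly effectively, at most $N_{n_i}^2$ tasks. Suppose also that for each of these tasks and each $r\ge N_{n_i}$, every block on $F$ of rank $\varphi(r)\le t_i$ has a refinement of rank $r$ that fulfils the task.*

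*Then $P$ has an extension $P'$, with bad set $B\cap T'$, such that each $T'_{k+1}$ is the edge set of a block on $T'_k$ that fulfils all the tasks of $T'_k$.*

*Proof.* Let $g(r)$ be the result of applying $\varphi$ to $r$ exactly $r^2$ times. This function is primitive recursive and increasing.

For large $i$, let $q_i$ be the largest $r$ with $g(r)\le t_i$. The sequence $(q_i)$ is computable and nondecreasing, and it satisfies the growth requirement in item 4. Move the stem so that $q_i\ge N_{n_i}$ for all $i$.

Given $F\subseteq T_i$, start with the block of all children of members of $F$, with the scales of $P$. It has rank $g(q_i)$. Fulfilling the tasks one at a time gives a block of rank $q_i$ that fulfils all of them. Blocks are finite objects, rank is decidable, and tasks are c.e. So we can find such a block by search.

Start from the stem, and repeat this search with each block's edge set as the next $F$. Use the blocks' vertex scales, the composed edge scales of $P$, and the corresponding ranks $q_i$. By Lemma 2, $B\cap T'$ satisfies item 5. ∎

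## 6. The requirements

Let $\Phi$ be a Turing functional from $\Omega$ to $2^\omega$. For $\tau\in E_n$, let $\Phi^\tau$ be the string it outputs in $n$ steps from $\tau$ and the edges that $\tau$ extends.

**Lemma 8.** *Every condition $P$ has an extension $P'$ such that one of the following holds.*

- *$\Phi(A)$ is partial for all $A\in[P']$.*
- *There is an address map $Y$ on $T'$ with $\Phi(A)=Y(A)$ for all $A\in[P']$. Moreover, $|\Phi^\rho|\ge n'_k$ for every $\rho\in T'_{k+1}$ that is not bad.*

*Proof.* Let $W_m=B\cup\{\rho\in T:|\Phi^\rho|\ge m\}$. If some $W_m$ is not abundant, (Av) gives the first alternative. Suppose all are abundant.

For $\tau\in F\subseteq T_i$, set the following task. Either $\tau\in B$, or the strings $\Phi^\rho$, for $\rho\in G$ extending $\tau$, all have length at least $n_i$ and share their first $n_i$ bits.

To fulfil it, apply Lemma 6 to $W_{n_i}$, obtaining rank $r^{2r}$. Colour each extension $\rho$ of $\tau$ by $\Phi^\rho{\restriction}n_i$, or by "short" if $|\Phi^\rho|<n_i$. There are $2^{n_i}+1\le r$ colours, so Lemma 5 gives a monochromatic thinning of rank $r$. If its colour is "short", then a large set of extensions of $\tau$ lies in $B$. In that case $\tau\in B$ by Lemma 2.

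Apply Lemma 7. Call $\tau\in T'_k$ *decided* if the outputs of all its children share a prefix of length $n'_k$. This property is decidable, and it holds for every $\tau$ that is not bad.

If $\tau$ and all its predecessors in $T'$ are decided, let $Y(\tau)$ be that prefix. Otherwise extend the parent's value by zeros to length $n'_k$. This $Y$ is as required. ∎

**Lemma 9.** *Let $Y$ be an address map on a condition $P$. There is an extension $P'$ such that, for every $A\in[P']$, the sequence $Y(A)$ is computable, or computes $A$, or computes a path of $S^A$.*

*Proof.* For $X\in2^\omega$, let $W_X=B\cup\{\rho\in T:Y(\rho)\not\prec X\}$.

*Case 1: some $W_X$ is not abundant.* Take $\tau\in T_i\setminus W_X^*$. For $j\ge i$ and $y\in\{0,1\}^{n_j}$, consider the set $\{\rho\in T_j:Y(\rho)=y\}$.

If $y\ne X{\restriction}n_j$, this set is contained in $W_X$, so it is not robust at $\tau$. If $y=X{\restriction}n_j$, it is robust at $\tau$ by Lemma 3(a). Robustness is decidable, so $X$ is computable. Hence $W_X$ is c.e., and (Av) gives an extension on which $Y(A)=X$.

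*Case 2: every $W_X$ is abundant.* For each pair $\tau,\tau'\in F$ with no common vertex, set the following task. Either one of $\tau,\tau'$ is in $B$, or $Y(\rho)\ne Y(\rho')$ for all $\rho,\rho'\in G$ extending $\tau,\tau'$ respectively.

We show how to fulfil it. Suppose $\tau,\tau'\notin B$, and take a block of rank $\varphi(r)\ge f(r^4)$ and height $j$. Strings of equal length are ordered lexicographically.

For $h\ge j$, let $y_h\in\{0,1\}^{n_h}$ be least such that the prolongation to $h$ has a $\tau$-thinning of rank $r$ with $Y\le y_h$ on all extensions of $\tau$. That prolongation also has a $\tau$-thinning of rank $r$ with $Y\ge y_h$ on all extensions of $\tau$. To see this, apply Lemma 5 to the colours $Y<y_h$ and $Y\ge y_h$. Minimality of $y_h$ excludes the first colour.

By compactness, choose $X$ such that every prefix of $X$ is a prefix of infinitely many $y_h$. Apply Lemma 6 to the original block, with $W_X$ and $\tau'$. This gives a $\tau'$-thinning of rank $r^4$ at some height $l$.

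Colour each extension $\rho'$ of $\tau'$ according to whether $Y(\rho')$ is less than, equal to, or greater than $X{\restriction}n_l$. Lemma 5 gives a monochromatic $\tau'$-thinning of rank $r$. Its colour is not "equal", since edges of that colour lie in $B$, while $\tau'\notin B$.

Choose $h\ge l$ with $y_h{\restriction}n_l=X{\restriction}n_l$. Prolong the $\tau'$-thinning to $h$. The result is a $\tau'$-thinning of the original block's prolongation to $h$.

If its colour is "less", combine it with the $\tau$-thinning on which $Y\ge y_h$. If its colour is "greater", combine it with the one on which $Y\le y_h$. Since $\tau$ and $\tau'$ have no common vertex, the combined block has rank $r$. It fulfils the task.

Now let $P'$ be given by Lemma 7, and let $A\in[P']$. Given $k$, enumerate $B$ until we have a finite set $B_k\subseteq B$ that witnesses all the tasks of $T'_k$. With oracle $Y(A)$, compute
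$$I_k=\{\tau\in T'_k\setminus B_k:\ Y(\rho)\prec Y(A)\text{ for some child }\rho\in T'_{k+1}\text{ of }\tau\}.$$
This family contains $A_{n'_k}$. By the tasks, any two of its members have a common vertex. By (G2), we can compute a vertex $x_k$ common to all of them. In particular, $x_k$ is a vertex of $A_{n'_k}$.

If the $x_k$ are pairwise comparable from some point on, then $Y(A)$ computes a path of $S^A$.

Otherwise $Y(A)$ can find arbitrarily large $k<l$ with $x_k\ne x_l{\restriction}n'_k$. These are two distinct vertices of $A_{n'_k}$, so by (G1) they determine it. Hence $Y(A)$ computes $A$. ∎

In the next lemma we regard $A$ as the function that sends $n$ to a code for $A_n$.

**Lemma 10.** *Let $P$ be a condition with stem $\sigma$, and let $\Gamma$ be a Turing functional. There is an extension $P'$ such that $\Gamma(C^A_Z)\ne A$ whenever $A\in[P']$ and $Z$ extends $\zeta(\sigma)$ for no selector $\zeta$.*

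*Proof.* For $\eta\in E_{n_1}$, let $D_\eta$ be the set of vertices $y$ such that $\Gamma^y(n_1)$ outputs $\eta$ within $|y|$ steps.

Say that a vertex $x\in U_l$ *can output* $\eta$ if $D_\eta\cap U_j$ is large at $x$ for some $j\ge l$. The same then holds for all larger $j$. For each $x\in U_1$ that can output some edge, choose one such edge $g(x)$.

Whenever $g(x)$ is defined and contains $x$, choose another vertex $x^+$ of $g(x)$ with $x^+{\restriction}n_0=x{\restriction}n_0$. The arcs $x\to x^+$ form a finite loopless graph of out-degree at most one. Such a graph has a proper 3-colouring.

Above each free vertex of $\sigma$, choose a large colour class. Let $R$ be the union of these classes. By Lemma 2, pick $\rho\in\operatorname{Box}_\sigma(R)\setminus B$.

Let $J$ be the set of vertices of $\rho$ above free vertices of $\sigma$. No $x\in J$ has $g(x)=\rho$, since then $x$ and $x^+$ would have the same colour.

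Let $J_0$ be the set of $x\in J$ for which $g(x)$ is undefined. Let $D$ be the set of vertices in $\bigcup_{l\ge1}U_l$ that extend a member of $J_0$ and can output $\rho$. Then $D$ is c.e. and disjoint from $J_0$. By (S1) and finiteness of the levels, if $1\le l\le j$ and $y\in U_l\setminus D$, then $D\cap U_j$ is small at $y$.

For sufficiently large $j$, define $R'\subseteq U_j$ as follows.

- Above $x\in J\setminus J_0$, take the vertices in $D_{g(x)}$.
- Above $x\in J_0$, take the vertices outside $D$.
- Elsewhere, take all vertices.

Then $R'$ is large for $\rho$. Pick $\rho'\in\operatorname{Box}_\rho(R')\setminus B$.

Let $W^*$ consist of $B$ and all edges of $T$ that have a vertex in $D$. Then $\rho'\notin W^*$. Suppose $\tau\in T_l\setminus W^*$ extends $\rho'$. The set $D\cap U_{l+1}$ is small at every vertex of $\tau$, and it has no member above a special vertex of $\tau$. Therefore
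$$W^*\cap\operatorname{Box}_\tau(U_{l+1}\setminus D)\subseteq B.$$
So $W^*\cap T_{l+1}$ is not robust at $\tau$. Lemma 3(b) gives an extension $P'$ with stem $\rho'$ that avoids $W^*$.

Take $A$ and $Z$ as in the statement. Then $A_{n_1}=\rho$, and $C^A_Z$ passes through some $x\in J$.

If $x\notin J_0$, then $\Gamma(C^A_Z)(n_1)=g(x)\ne\rho$. If $x\in J_0$ and $\Gamma(C^A_Z)(n_1)=\rho$, then $C^A_Z{\restriction}n_l\in D$ for all large $l$, which $P'$ forbids. In both cases $\Gamma(C^A_Z)\ne A$. ∎

**Lemma 11.** *Let $Y$ be an address map on a condition $P$ that differs from every selector at the stem. There is an extension $P'$, with $Y$ as its only new selector, such that $A\le_TC^A_{Y(A)}$ for all $A\in[P']$.*

*Proof.* Move the stem so that $r_i\ge2N_{n_i}$ for all $i$.

Let $v\in U_i$ be free in some $\tau\in T_i$. Every child of $\tau$ has at least two vertices above $v$. So (L2) implies that singletons are small at $v$. An inclusion-minimal large set at $v$ is therefore a union of two small sets.

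By repeatedly removing minimal large sets, we can effectively choose pairwise disjoint large sets $R_{v,\tau}$ of extensions of $v$ in $U_{i+1}$, one for each $\tau\in T_i$.

For every $\tau\in T$, the vertex $v_\tau=\tau(Y(\tau))$ is free. Starting from the stem, keep only those children of $\tau$ whose vertices above $v_\tau$ all lie in $R_{v_\tau,\tau}$. Make $Y$ a selector. Keep the ranks, and restrict the scales and the bad set.

To check (L2), take a set that is large at the remaining free vertices of $\tau$. Replace its part above $v_\tau$ by $R_{v_\tau,\tau}$, and apply (L2) for $P$.

Now let $A\in[P']$ and $C=C^A_{Y(A)}$. Then $A_{n_i}$ is the unique $\tau\in T_i$ with
$$C{\restriction}n_{i+1}\in R_{C\restriction n_i,\ \tau}.$$
So $C$ computes $A$. ∎

## 7. Proof of the theorem

List the functionals from $\Omega$ to $2^\omega$ as $(\Phi_e)$. List the functionals from $\omega^\omega$ to $\omega^\omega$ as $(\Gamma_e)$. Start with the initial condition. At stage $e$, extend the current condition in four steps.

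1. Apply Lemma 8 to $\Phi_e$. If it gives an address map $Y_e$, apply Lemma 9 to $Y_e$.
2. Suppose $Y_e$ exists and differs from every current selector at some edge that is not bad. Then move the stem to that edge and call the stage *active*. Whether or not the stage is active, move the stem further to a level $m_e\ge e$.
3. Apply Lemma 10 successively to $\Gamma_0,\dots,\Gamma_e$.
4. If the stage is active, apply Lemma 11 to $Y_e$.

By compactness, some $A$ lies in $[P]$ for every condition $P$ constructed. Put $S=S^A$, so that $S\equiv_TA$.

Let $\mathcal Z_e$ be the finite set of addresses $\zeta(A)$, for the selectors $\zeta$ present at the start of stage $e$. Each of these addresses is computable from $A$. By Lemma 11, each corresponding path computes $A$.

**Every path computable from $A$ computes $A$.** Such a path has address $Z=\Phi_e(A)=Y_e(A)$ for some $e$. If stage $e$ is active, then $Z\in\mathcal Z_{e+1}$. Otherwise arbitrarily long prefixes of $Z$ are prefixes of members of the finite set $\mathcal Z_e$, so $Z\in\mathcal Z_e$.

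**Every path that computes $A$ is computable from $A$.** Suppose $\Gamma_i(C^A_Z)=A$. Step 3 gives, for every $e\ge i$,
$$Z{\restriction}m_e\in\{Z'{\restriction}m_e:Z'\in\mathcal Z_e\}.\tag{$*_e$}$$

Let $Z'$ witness $(*_e)$, and suppose $Z'\notin\mathcal Z_i$. Then $Z'$ was added at an active stage $d$ with $i\le d<e$. Since $m_d\le m_e$, we have $Z{\restriction}m_d=Z'{\restriction}m_d$. By step 2 of stage $d$, this string is not a prefix of any member of $\mathcal Z_d$. That contradicts $(*_d)$.

So arbitrarily long prefixes of $Z$ are prefixes of members of the finite set $\mathcal Z_i$. Hence $Z\in\mathcal Z_i$, and $C^A_Z\le_TA$. This proves part 2 of the theorem.

**Minimality.** Only countably many paths of $S$ compute $A$, so $A$ is not computable.

Let $X\le_TA$ be a noncomputable element of $2^\omega$. By step 1, $X$ computes $A$ or a path of $S$. In the second case that path is computable from $A$, so it computes $A$. In both cases $X\equiv_TA$.

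**Hyperimmune-freeness.** Let $p\le_TA$ be a function. Take $\Phi_e$ to be the functional that outputs $0$ at position $n$ once the computations of $p(0),\dots,p(n)$ from its oracle have halted.

Then $\Phi_e(A)$ is total, so the second alternative of Lemma 8 held at stage $e$. This gives a computable bound on the time and use of these computations. Each $E_n$ is finite and effectively given, so $p$ has a computable upper bound.

**Continuum many trees.** Before any stage, we may move the stem to a level $n$ such that $2^n$ exceeds the number of selectors. The stem then has a free vertex. As in the proof of Lemma 11, there are two disjoint large sets above that vertex. By Lemma 2, the stem has two distinct children that are not bad.

We may move the stem to either child. Making this choice before every stage gives continuum many different $A$. By (G1), these give continuum many different trees $S^A$. ∎
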